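\documentclass[a4paper]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{Span}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\uu}{\mathfrak u}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fact}[teo]{Fact}
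\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}

\begin{document}

\title{Positive representations and minimal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A representation of a closed surface group into a semisimple Lie group $G$ has one entropy for each simple root of $G$. We show that these entropies are always at least one, and that equality singles out the positive representations. If $G$ is simple and either split or complex, all of them equal one exactly when the representation is Hitchin. If $G$ carries a $\Theta$-positive structure, a Zariski dense representation is $\Theta$-positive exactly when the entropies of the roots in $\Theta$ equal one, and exactly when it has a boundary map of bounded variation. The representations are not assumed to be Anosov, or even discrete. The inequality holds for every one-ended hyperbolic group, and only virtual surface groups have Zariski dense representations attaining it.
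\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

O.~Guichard and A.~Wienhard \cite{GW} extended Lusztig's total positivity to four families of simple Lie groups. The resulting $\Theta$-positive representations of a closed surface group are Anosov \cite{GLW} and fill out connected components of the representation variety \cite{BGLPW}. They include the Hitchin representations \cite{Hit,FG} and the maximal representations into groups of tube type \cite{BIW}. For punctured surfaces, O.~Guichard, E.~Rogozinnikov and A.~Wienhard \cite{GRW} parametrized the positive framed representations as one piece of a much larger space of transverse ones. This piece is cut out by the positive semigroup. It is natural to ask what distinguishes positive representations when no semigroup is given in advance.

For $\PSL_2(\R)$ and for Hermitian groups there is a classical answer. A numerical invariant, the Euler or Toledo number, is defined for all representations and satisfies a sharp inequality, and the higher rank Teichm\"uller space is the locus of equality \cite{Gol,BIW}. Characteristic numbers cannot play this role in general, since a Hitchin component may share them with other components \cite{Hit}. The Anosov property cannot either: there are Borel Anosov representations that are not Hitchin, even in even dimension \cite{YZ}.

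A different candidate comes from dynamics. R.~Potrie and A.~Sambarino \cite{PS} discovered that the entropy of every simple root is equal to one on the Hitchin component. This was extended to other positive representations in \cite{PSW1,PSW2,Sam}, and to all of them by Z.~Yao \cite{Yao}. For Anosov representations the entropy is at least one, because it bounds the Hausdorff dimension of the limit curve \cite{GMT,PSW1}. In rank one, the converse to such results is Bowen's rigidity theorem \cite{Bow} and its extensions \cite{BJ,Bou,Yue,BK02}. In higher rank, the converses we know of concern $\PSL_n(\CC)$, either near the Hitchin locus \cite{BPSW} or under a hyperconvexity assumption \cite{FPV}. In a related direction, C.~Davalo \cite{Dav} characterized maximality by hyperconvexity for certain Anosov representations into $\Sp_{2n}(\R)$.

In this article we prove the inequality on the whole representation variety, and we prove the converse for all four families. The precise statements are as follows.

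Let $G$ be a connected semisimple Lie group of adjoint type without compact factors. Let $\Delta$ be its set of simple restricted roots, and let $\mu$ and $\lambda$ be the Cartan and Jordan projections. For a hyperbolic group $\Gamma$, a homomorphism $\rho\colon\Gamma\to G$ and $\alpha\in\Delta$, the \emph{entropy} and the \emph{critical exponent} are
\[
h_\alpha(\rho)=\inf\Bigl\{s>0:\sum_{[\gamma]}e^{-s\alpha(\lambda(\rho(\gamma)))}<\infty\Bigr\},\qquad
\delta_\alpha(\rho)=\inf\Bigl\{s>0:\sum_{\gamma\in\Gamma}e^{-s\alpha(\mu(\rho(\gamma)))}<\infty\Bigr\}.
\]
The first sum runs over the conjugacy classes of elements of infinite order, and $\inf\varnothing=\infty$. Throughout, $S$ is a closed oriented surface of genus at least two.

\begin{teo}\label{thm:A}
Let $\Gamma$ be a one-ended hyperbolic group and let $\rho\colon\Gamma\to G$ be any homomorphism.
\begin{enumerate}
\item For every simple root $\alpha$ one has $h_\alpha(\rho)\geq1$.
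\item Let $G$ be simple and either split or complex, and let $\Gamma=\pi_1(S)$. Then $h_\alpha(\rho)=1$ for all $\alpha\in\Delta$ if and only if $\rho$ is a Hitchin representation. In the complex case this means that $\rho$ is conjugate to a Hitchin representation into the split real form.
\end{enumerate}
\end{teo}

For general positive structures, only the roots in $\Theta$ matter (see Table~\ref{tab}). We write $\F$ for the flag variety associated with $\Theta$.

\begin{teo}\label{thm:B}
Suppose that $G$ has a $\Theta$-positive structure, and let $\rho\colon\pi_1(S)\to G$ have Zariski dense image. The following are equivalent:
\begin{enumerate}
\item $\rho$ is $\Theta$-positive;
\item $h_\alpha(\rho)=1$ for all $\alpha\in\Theta$;
\item $\delta_\alpha(\rho)=1$ for all $\alpha\in\Theta$;
\item there is a $\rho$-equivariant map $\partial\pi_1(S)\to\F$ of bounded variation.
\end{enumerate}
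\end{teo}

\begin{table}[ht]
\begin{tabular}{c|c|c}
Group & Roots in $\Theta$ & Zariski dense minimizers\\ \hline
split & all simple roots & Hitchin\\
Hermitian of tube type & the long simple root & maximal\\
$\SO_0(p,q)$, $2\leq p<q$ & the $p-1$ long simple roots & $\Theta$-positive\\
$F_{4(4)}$, $E_{6(2)}$, $E_{7(-5)}$, $E_{8(-24)}$ & the two long simple roots & $\Theta$-positive
\end{tabular}
\medskip
\caption{The equality case of $h_\alpha\geq1$, $\alpha\in\Theta$}\label{tab}
\end{table}

In particular, one can read off from the unmarked length spectrum whether a Zariski dense representation is positive. We also get a dichotomy for limit curves.

\begin{cor}
A Zariski dense $\Theta$-Anosov representation of $\pi_1(S)$ into a group with a $\Theta$-positive structure is positive if its limit curve has finite length, and is not positive otherwise.
\end{cor}

Finally, equality for a single root already restricts both $\Gamma$ and $G$. No positive structure is assumed here.

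\begin{teo}\label{thm:C}
Let $\Gamma$ be a one-ended hyperbolic group, let $\rho\colon\Gamma\to G$ have Zariski dense image, and let $\alpha\in\Delta$. Then $h_\alpha(\rho)>1$ and $\delta_\alpha(\rho)>1$, unless $\Gamma$ is virtually a closed surface group and the root space $\g_\alpha$ has real dimension one.
\end{teo}

Zariski density cannot be dropped from Theorem~\ref{thm:B} (Section~\ref{sec:examples}). We do not treat surfaces with punctures.

The proof has three parts. First, the sums of $e^{-\alpha(\mu(\rho(\gamma)))}$ over spheres in $\Gamma$ are bounded below and supermultiplicative. So they stay bounded if the entropy is one, and this produces a boundary map of bounded variation. Second, such a map is almost straight at most small scales, and the group blows these scales up to the whole circle. This forces the curve to be tangent to simple root directions, with constant signs. Third, integrating these directions lands in the positive semigroup. The blow-up is in the spirit of \cite{Bow,Bou}. The difference is that the action is not conformal, and that nothing is known in advance about continuity or transversality of the boundary map.

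\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the Lie theory, and Section~\ref{sec:top} the geometry of $\Gamma$. Section~\ref{sec:sums} proves the inequality and shows that equality requires a surface group. Section~\ref{sec:map} constructs the boundary map. Section~\ref{sec:bv} studies equivariant curves of bounded variation and proves Theorems~\ref{thm:B} and~\ref{thm:C}. Section~\ref{sec:nondense} completes the proof of Theorem~\ref{thm:A}. Section~\ref{sec:examples} contains examples.

\section{Preliminary observations}\label{sec:prelim}

The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Semisimple Lie groups and flag varieties}

Fix a maximal compact subgroup $K$, a Cartan subspace $\aaa$ and a positive system. Let $M$ be the centralizer of $\aaa$ in $K$. If a root space $\g_\alpha$ has dimension at least two, then $M^0$ acts transitively on its unit sphere \cite{Kos}. For each $g\in G$ we choose a decomposition $g=k_g\exp(\mu(g))\,l_g$ with $k_g,l_g\in K$.

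A nonempty subset $\Theta\subset\Delta$ determines opposite parabolic subgroups $P^\pm=L\,\U^\pm$ and the flag variety $\F=G/P^+$. For $\Theta=\{\alpha\}$ we write $\F_\alpha$ for this flag variety and $\mathfrak p_\alpha$ for the Lie algebra of $P^+$.

For each $\alpha\in\Delta$ there is an irreducible representation $V_\alpha$ with the following properties (\cite{Tits}; see \cite[Section~3]{GGKW}). Its highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$. The highest weight space is a line $\R v_\alpha$. Every other weight is obtained from $\chi_\alpha-\alpha$ by subtracting simple roots. The weight space of $\chi_\alpha-\alpha$ is $\g_{-\alpha}v_\alpha\cong\g_{-\alpha}$.

We use a $K$-invariant scalar product for which the weight spaces are orthogonal and $|v_\alpha|=1$. Then $g$ acts on $V_\alpha$ with norm $e^{\chi_\alpha(\mu(g))}$ and spectral radius $e^{\chi_\alpha(\lambda(g))}$. The ratio of its second singular value to the first is
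\[
w_\alpha(g):=e^{-\alpha(\mu(g))}.
\]
The weights $\chi_\alpha$ form a basis of $\aaa^*$. We identify $\F_\alpha$ with the orbit of $[v_\alpha]$ in $\PP(V_\alpha)$, and $\F$ with a submanifold of $\prod_{\alpha\in\Theta}\PP(V_\alpha)$. Put $\Xi(g)=k_gP^+\in\F$ and $\Xi_\alpha(g)=[k_gv_\alpha]$.

The following estimates are standard (compare \cite[Appendix~A]{BPS}).

\begin{lem}\label{lem:cartan}
For $g\in G$ and $s$ in a fixed compact set, $\mu(gs)-\mu(g)$ and $\mu(sg)-\mu(g)$ are bounded, and
\[
d\bigl(\Xi_\alpha(gs),\Xi_\alpha(g)\bigr)\leq Cw_\alpha(g),\qquad d\bigl(\Xi_\alpha(sg),s\,\Xi_\alpha(g)\bigr)\leq Cw_\alpha(g).
\]
\end{lem}

\begin{proof}
In every $V_\beta$ the norms of $g$, $gs$ and $sg$ are comparable, which gives the first claim. The image of the unit ball of $V_\alpha$ under $g/\|g\|$ contains a unit vector of the line $\Xi_\alpha(g)$ and lies within $w_\alpha(g)$ of that line. So its images under $gs/\|gs\|$ and $sg/\|sg\|$ lie within $Cw_\alpha(g)$ of the lines $\Xi_\alpha(g)$ and $s\,\Xi_\alpha(g)$ respectively.
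\end{proof}

\subsection{Affine charts and root directions}\label{sec:charts}

Let $V'_\alpha=v_\alpha^\perp$. For $g\in G$, let $D_{g,\alpha}$ be the restriction of $e^{(\alpha-\chi_\alpha)(\mu(g))}\exp(\mu(g))$ to $V'_\alpha$. It has norm one and is the identity on $\g_{-\alpha}v_\alpha$.

Given $l\in K$ and $D\in\End(V'_\alpha)$, define a map $\psi$ on the complement of the hyperplane $\PP(l^{-1}V'_\alpha)$, and a linear map $T\colon\Lambda^2V_\alpha\to V'_\alpha$, by
\[
\psi([p])=D\Bigl(\frac{lp}{\langle lp,v_\alpha\rangle}-v_\alpha\Bigr),\qquad
T(p\wedge q)=D\bigl(\langle lp,v_\alpha\rangle\, lq-\langle lq,v_\alpha\rangle\, lp\bigr).
\]
They are related by
\begin{equation}\label{eq:psiT}
\psi([q])-\psi([p])=\frac{T(p\wedge q)}{\langle lp,v_\alpha\rangle\langle lq,v_\alpha\rangle},\qquad
\frac{d}{dt}\psi([p(t)])=\frac{T(p\wedge\dot p)}{\langle lp,v_\alpha\rangle^2}.
\end{equation}
For $(l,D)=(l_g,D_{g,\alpha})$ we write $\psi_{g,\alpha}$. Then
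\begin{equation}\label{eq:action}
g\cdot x=k_g\bigl[v_\alpha+w_\alpha(g)\,\psi_{g,\alpha}(x)\bigr].
\end{equation}

\begin{lem}\label{lem:wedge}
Let $W\subset\Lambda^2V_\alpha$ be a $G$-submodule containing a nonzero vector $p\wedge q$ with $[p]\in\F_\alpha$. If $D$ is the identity on $\g_{-\alpha}v_\alpha$, then $T(W)\supset\g_{-\alpha}v_\alpha$.
\end{lem}

\begin{proof}
The subspace $N=\{q: v_\alpha\wedge q\in W\}$ strictly contains $\R v_\alpha$ and is invariant under the minimal parabolic subgroup. By Engel's theorem it contains a weight vector $q\notin\R v_\alpha$ that all positive root spaces map into $\R v_\alpha$. As $q$ is not a highest weight vector, some simple root space $\g_\beta$ does not annihilate it. So $q$ has weight $\chi_\alpha-\beta$, which forces $\beta=\alpha$. Since $\g_{-\alpha}$ is an irreducible $M$-module, $N\supset\g_{-\alpha}v_\alpha$. Finally $W=l^{-1}W$, and $T(l^{-1}(v_\alpha\wedge q))=q$ for $q\in\g_{-\alpha}v_\alpha$.
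\end{proof}

\begin{df}
For $\alpha\in\Theta$, let $\Cc_\alpha$ be the set of pairs $(gP^+,\tau)$ with $g\in G$, where $\tau$ is the unit tangent vector to $\F_\alpha$ at $[gv_\alpha]$ in the direction of $gYv_\alpha$, for some $Y\in\g_{-\alpha}\smallsetminus\{0\}$.
\end{df}

This set is $G$-invariant. It is compact, because the minimal parabolic subgroup preserves the image of $\g_{-\alpha}$ in $\g/\mathfrak p_\alpha$, so that we may take $g\in K$.

Let $\uu_\alpha$ be the sum of the root spaces $\g_{-\beta}$ with $\beta\equiv\alpha$ modulo $\Span(\Delta\smallsetminus\Theta)$. It injects into $\g/\mathfrak p_\alpha$. The group $\U^+$ fixes its image pointwise, because the coefficients of a root all have the same sign. So the fibre of $\Cc_\alpha$ over $P^+$ consists of the directions of $L\cdot(\g_{-\alpha}\smallsetminus\{0\})\subset\uu_\alpha$.

\subsection{Groups with positive structure}\label{sec:pos}

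Suppose that $G$ has a $\Theta$-positive structure. Then $P^-=\omega P^+\omega^{-1}$ for a lift $\omega$ of the longest element of the Weyl group. The flags transverse to $\omega P^+$ form the open cell $\U^-P^+$, which is the complement of the hyperplanes $\PP(V'_\alpha)$, $\alpha\in\Theta$. Let $\U_*$ be the set of $u\in\U^-$ such that $uP^+$ is transverse to $P^+$.

\begin{fact}[\cite{GW}; see also {\cite[Section~2]{GRW}}]\label{fact:GW}
For $\alpha\in\Theta$ there is an $L^0$-invariant closed convex cone $c_\alpha\subset\uu_\alpha$ with nonempty interior and containing no line. There is a sequence $\alpha_1,\dots,\alpha_N$ in $\Theta$, containing every element of $\Theta$, with the following property. For each choice of signs $\eps\in\{\pm1\}^\Theta$, the set
\[
\U^\eps_{>0}=\{\exp(Y_1)\cdots\exp(Y_N): Y_j\in\eps_{\alpha_j}\mathring c_{\alpha_j}\}
\]
is an open subsemigroup of $\U^-$ and a connected component of $\U_*$.
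\end{fact}

The closure $\U^\eps_{\geq0}$ is therefore a semigroup containing $\exp(\eps_\alpha c_\alpha)$, and
\begin{equation}\label{eq:semigroup}
\U^\eps_{\geq0}\cap\U_*=\U^\eps_{>0},\qquad \U^\eps_{>0}\,\U^\eps_{\geq0}\subset\U^\eps_{>0}.
\end{equation}
For the last inclusion, write $uv=(uvv_j^{-1})v_j$ with $v_j\in\U^\eps_{>0}$ tending to $v$.

A tuple of flags is \emph{positive} if it is a $G$-translate of $(\omega P^+,P^+,u_1P^+,u_1u_2P^+,\dots)$, with all $u_i$ in the same $\U^\eps_{>0}$. As in \cite{GLW} we allow every $\eps$; the different choices are permuted by automorphisms of $G$. Subtuples and cyclic permutations of positive tuples are positive. A representation of $\pi_1(S)$ is \emph{$\Theta$-positive} if there is an equivariant map $\partial\pi_1(S)\to\F$ taking cyclically ordered tuples to positive tuples.

\begin{fact}\label{fact:GLW}
A $\Theta$-positive representation is $\Theta$-Anosov, and its boundary map is positive \cite{GLW}. For split $G$, the $\Delta$-positive representations are the Hitchin representations, that is, the deformations of Fuchsian representations composed with a principal homomorphism \cite{FG}.
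\end{fact}

\begin{lem}\label{lem:cone}
Let $\alpha\in\Theta$. Then $\g_{-\alpha}$ is a line, and interior points of $c_\alpha$ have a nonzero $\g_{-\alpha}$-component. The fibre of $\Cc_\alpha$ over $P^+$ has two connected components, one in $c_\alpha$ and one in $-c_\alpha$.
\end{lem}

\begin{proof}
Flow by a regular element of the Weyl chamber and rescale. This shows that the $\g_{-\alpha}$-component of a vector of $c_\alpha$ lies in $c_\alpha$. So $c_\alpha\cap\g_{-\alpha}$ is a nonzero $M^0$-invariant cone containing no line. Hence it is a half-line and $\dim\g_{-\alpha}=1$. The second claim follows because the projection to $\g_{-\alpha}$ is open. The third follows from $L=L^0M$.
\end{proof}

Thus the connected components of the fibres of $\Cc_\alpha$ form a $G$-equivariant double cover of $\F$. We call it the \emph{sign cover} of $\alpha$. Over $\U^-P^+$ it is trivialized by the left translates of $\pm c_\alpha$.

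\section{Topological data}\label{sec:top}

Let $\Gamma$ be a one-ended hyperbolic group, so that $\partial\Gamma$ is connected. It acts properly and cocompactly on a proper geodesic space $X$ with base point $o$. For $\Gamma=\pi_1(S)$ we take $X=\HH^2$ and $\partial\Gamma=S^1$. We write $|\gamma|=d(o,\gamma o)$, and $\ell(\gamma)$ for the stable translation length.

\subsection{Annuli and shadows}

Fix $R_0$ such that every point of $X$ lies within $R_0$ of $\Gamma o$ and within $R_0$ of a geodesic ray from $o$. Let
\[
A_n=\{\gamma\in\Gamma: \bigl||\gamma|-n\bigr|\leq R_0\}.
\]
For $R\geq R_0$, the \emph{shadow} $O_R(\gamma)$ is the closed set of endpoints of rays from $o$ that meet the closed ball $B(\gamma o,R)$. We use the following standard properties, in which the constants do not depend on $n$.
\begin{itemize}
\item The shadows of the elements of $A_n$ cover $\partial\Gamma$ with multiplicity at most $M_R$. Their diameters tend to zero as $n\to\infty$.
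\item If $\gamma,\gamma'\in A_n$ have intersecting shadows, then $|\gamma^{-1}\gamma'|\leq C_R$.
\item If $\bigl||\gamma|-n\bigr|$ is bounded, then $\gamma o$ is at bounded distance from $A_no$.
\item For $\Gamma=\pi_1(S)$ and $\gamma\neq e$, let $b_\gamma\in S^1$ be the direction of $\gamma^{-1}o$ seen from $o$. If an arc $I$ stays at distance at least $c$ from $b_\gamma$, then $\gamma I\subset O_R(\gamma)$ for some $R=R(c)$.
\end{itemize}

\begin{lem}\label{lem:lusin}
Let $m$ be a finite Borel measure on $\partial\Gamma$, and let $\tau$ be a bounded Borel function with values in a Euclidean space. For fixed $R$,
\[
\sum_{\gamma\in A_n}\ \inf_{e}\int_{O_R(\gamma)}|\tau-e|\,dm\longrightarrow0\qquad(n\to\infty),
\]
where the infimum is over constant vectors $e$.
\end{lem}

\begin{proof}
This is clear for continuous $\tau$. Changing $\tau$ by $\eta$ in $L^1(m)$ changes the sum by at most $M_R\eta$.
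\end{proof}

\subsection{Thin arcs in the boundary}

\begin{lem}\label{lem:holes}
Suppose that $\Gamma$ is not virtually a closed surface group. Then any two distinct points of $\partial\Gamma$ are joined by an arc $J$ such that the union $Y$ of the rays from $o$ to $J$ has the following property. For every $r$ there is $r'$ such that each point of $Y$ lies within $r'$ of a point of $\Gamma o$ whose distance to $Y$ is at least $r$.
\end{lem}

\begin{proof}
The boundary is doubling and linearly connected \cite{BK05}, so any two points are joined by a quasi-arc $J$ \cite{Mac}. As in \cite{BK05}, there is a quasi-isometric embedding of a quadrant of $\HH^2$ into $X$ whose image is at finite Hausdorff distance from $Y$.

If the property fails for some $r$, a fixed neighbourhood of $Y$ contains arbitrarily large balls. Move their centres back near $o$ by $\Gamma$ and pass to a limit. We obtain a quasi-isometry onto $X$ from a quadrant, a half-plane or the whole of $\HH^2$. So $\partial\Gamma$ is an arc or a circle. It is not an arc, since $\Gamma$ has no finite orbit in $\partial\Gamma$. If it is a circle, $\Gamma$ is virtually a surface group \cite{Tuk,Gab,CJ}.
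\end{proof}

\section{Sums over spheres and the entropy inequality}\label{sec:sums}

Fix $\rho\colon\Gamma\to G$ and $\alpha\in\Delta$. We often write $\gamma$ for $\rho(\gamma)$. Our main object is
\[
Z_n^\alpha=\sum_{\gamma\in A_n}w_\alpha(\gamma).
\]
We shall use two reductions. First, $h_\alpha$ and $\delta_\alpha$ do not increase on passing to a subgroup of finite index. Second, $\lambda\circ\rho$, and hence $h_\alpha$, is unchanged when $\rho$ is replaced by its semisimplification \cite[Section~2.5]{GGKW}. The semisimplification has reductive Zariski closure, and it lies in a proper Levi subgroup if $\rho$ itself is not reductive.

\subsection{Products}

The next lemma is a variant of results of Abels--Margulis--Soifer \cite{AMS}, Benoist \cite{Ben} and Quint \cite{Qui}.

\begin{lem}\label{lem:prod}
Suppose that the Zariski closure $H$ of $\rho(\Gamma)$ is reductive, Zariski connected and not abelian. There are a finite set $\Phi\subset\Gamma$ and a constant $C$ with the following properties.
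\begin{enumerate}
\item For every $\gamma$ there is $s\in\Phi$ with $\|\lambda(\gamma s)-\mu(\gamma)\|\leq C$ and $\ell(\gamma s)\geq|\gamma|-C$.
\item If $\rho$ is Zariski dense, then for all $\gamma,\eta$ there is $s\in\Phi$ with $\|\mu(\gamma s\eta)-\mu(\gamma)-\mu(\eta)\|\leq C$ and $|\gamma s\eta|\geq|\gamma|+|\eta|-C$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a subset of $\Gamma$ \emph{small} if its image is not Zariski dense in $H$. Finitely many small sets do not cover $\Gamma$. For $a,b\in\partial\Gamma$, the set $\{s:sb=a\}$ is small, since it is empty or a coset of a virtually cyclic group.

(1) Suppose not. Then there is a sequence $\gamma_j$ such that, for every fixed $s$ and $C$, the conclusion fails for large $j$. We may assume that $\gamma_jo\to b$ and $\gamma_j^{-1}o\to a$ in $\partial\Gamma$, and that $\gamma_j/\|\gamma_j\|\to T_\beta\neq0$ in $\End(V_\beta)$ for all $\beta\in\Delta$. The span of $\rho(\Gamma)$ in $\End(V_\beta)$ is a semisimple algebra containing $T_\beta$, so its trace form is nondegenerate. Hence $\{s:\tr(T_\beta s)=0\}$ is small.

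Choose $s$ with $sb\neq a$ and $\tr(T_\beta s)\neq0$ for all $\beta$. The first condition bounds $|\gamma_j|-\ell(\gamma_js)$. The second makes the spectral radius of $\gamma_js$ comparable to $\|\gamma_j\|$ in every $V_\beta$, which bounds $\lambda(\gamma_js)-\mu(\gamma_j)$. This is a contradiction.

(2) Argue in the same way with a sequence $(\gamma_j,\eta_j)$. Let $\gamma_j/\|\gamma_j\|\to T_\beta$ and $\eta_j/\|\eta_j\|\to T'_\beta$, and let $\gamma_j^{-1}o\to a$ and $\eta_jo\to b$ in $X\cup\partial\Gamma$. As $V_\beta$ is irreducible, we can choose $s$ with $T_\beta sT'_\beta\neq0$ for all $\beta$, and with $sb\neq a$ if $a,b\in\partial\Gamma$. Then $\|\gamma_js\eta_j\|$ is comparable to $\|\gamma_j\|\|\eta_j\|$ in every $V_\beta$, and the Gromov product of $\gamma_j^{-1}o$ and $s\eta_jo$ is bounded.
\end{proof}

A conjugacy class of translation length $\ell>0$ contains $O(\ell+1)$ elements $\gamma$ with $|\gamma|\leq\ell+C$, since the axis of such an element passes at bounded distance from $o$. So under the hypotheses of Lemma~\ref{lem:prod}, part (1) gives, for $t\in[1,2]$ and large $n$,
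\begin{equation}\label{eq:classes}
\sum_{[\gamma]:\,|\ell(\gamma)-n|\leq C}e^{-t\alpha(\lambda(\gamma))}\ \geq\ \frac cn\sum_{\gamma\in A_n}w_\alpha(\gamma)^t.
\end{equation}

\subsection{The lower bound}

\begin{lem}\label{lem:chain}
Let $g_1,g_2\in\Gamma$ act proximally on $V_\alpha$, with distinct attracting lines. Let $J\subset\partial\Gamma$ be a closed connected set containing their attracting fixed points $g_1^+$ and $g_2^+$. Then there is $c>0$ such that, for all $n\geq1$,
\[
\sum_{\gamma\in A_n,\ O_{R_0}(\gamma)\cap J\neq\varnothing}w_\alpha(\gamma)\geq c.
\]
In particular $Z_n^\alpha\geq c$.
\end{lem}

\begin{proof}
As $J$ is connected, there is a chain of distinct elements $\gamma_1,\dots,\gamma_k$ of $A_n$ whose shadows meet $J$, such that consecutive shadows intersect, the first contains $g_1^+$ and the last contains $g_2^+$. The elements $\gamma_1$ and $\gamma_k$ are at bounded distance from powers $g_1^{n_1}$ and $g_2^{n_2}$, where $n_i\to\infty$ with $n$. By Lemma~\ref{lem:cartan},
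\[
d\bigl(\Xi_\alpha(g_1^{n_1}),\Xi_\alpha(g_2^{n_2})\bigr)\leq C\sum_iw_\alpha(\gamma_i).
\]
The left side converges to the distance between the two attracting lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
We may assume that $h_\alpha(\rho)<\infty$, and that the Zariski closure $H$ is reductive and Zariski connected. Every $\gamma$ of infinite order satisfies $\alpha(\lambda(\gamma))>0$, for otherwise its powers would contribute infinitely many terms equal to $1$. So $\gamma$ is proximal on $V_\alpha$. Since $\Gamma$ has commutators of infinite order, $H$ is not abelian.

The attracting lines are not all equal. Otherwise $\gamma$ and $\gamma^{-1}$ would both expand this line. Lemma~\ref{lem:chain} now gives $Z^\alpha_n\geq c$. By \eqref{eq:classes}, the series defining $h_\alpha$ diverges at $1$.
\end{proof}

If $\rho$ is Zariski dense, its image contains an element that is proximal on $V_\alpha$ \cite{Ben}, and some conjugate of it has a different attracting line. So Lemma~\ref{lem:chain} applies, and
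\begin{equation}\label{eq:lower}
Z_n^\alpha\geq c_0>0\qquad\text{for all }n\geq1.
\end{equation}
In particular $\delta_\alpha(\rho)\geq1$.

\subsection{The case of equality}

\begin{prop}\label{prop:dich}
Let $\rho$ be Zariski dense. If $Z^\alpha_n$ is unbounded, then $h_\alpha(\rho)>1$ and $\delta_\alpha(\rho)>1$.
\end{prop}

\begin{proof}
Consider the map $(\gamma,\eta)\mapsto\gamma s\eta$ on $A_n\times A_m$, with $s$ given by Lemma~\ref{lem:prod}(2). The point $\gamma o$ is at bounded distance from the point at distance $n$ on the segment $[o,\gamma s\eta o]$. So this map has fibres of bounded size. Its values are at bounded distance from $A_{n+m}$. Hence $Z^\alpha_nZ^\alpha_m\leq C_1Z^\alpha_{n+m}$ for some constant $C_1$.

If $Z^\alpha_n\geq2C_1$ for one $n$, then $Z^\alpha_{kn}\geq2^kC_1$ for all $k$. On $A_{kn}$ we have $w_\alpha\geq e^{-Ckn}$. So $\sum_{A_{kn}}w_\alpha^t$ still grows exponentially in $k$ for $t$ slightly larger than $1$. This gives $\delta_\alpha>1$, and \eqref{eq:classes} gives $h_\alpha>1$.
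\end{proof}

\begin{prop}\label{prop:surface}
Let $\rho$ be Zariski dense. If $Z^\alpha_n$ is bounded, then $\Gamma$ is virtually a closed surface group.
\end{prop}

\begin{proof}
Suppose not. Take $g_1,g_2$ as in Lemma~\ref{lem:chain}, and join $g_1^+$ to $g_2^+$ by an arc $J$ as in Lemma~\ref{lem:holes}. For the products of Lemma~\ref{lem:prod}(2), the segment $[o,\eta s\zeta o]$ passes within a fixed distance $r_0$ of $\eta o$.

The set $Y$ is quasiconvex and contains $o$. So there is $\kappa$ with the following property: if a geodesic $\sigma$ from $o$ satisfies $d(\sigma(t_0),Y)>\kappa$, then $d(\sigma(t),Y)\geq t-t_0-\kappa$ for $t\geq t_0$. Fix $r>r_0+\kappa$, let $r'$ be given by Lemma~\ref{lem:holes}, and put
\[
\mathcal H=\{\eta\in\Gamma: r\leq d(\eta o,Y)\leq r'\}.
\]
A geodesic from $o$ passes within $r_0$ of only a bounded number of points of $\mathcal Ho$.

Every element whose shadow meets $J$ is at bounded distance from $\mathcal H$. Summing Lemma~\ref{lem:chain} over $n$ therefore gives $\sum_{\eta\in\mathcal H}w_\alpha(\eta)=\infty$.

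Now consider the products $\eta s\zeta$, where $\eta\in\mathcal H$, $|\eta|\leq N/2$ and $\zeta\in A_{N-\lfloor|\eta|\rfloor}$. They are at bounded distance from $A_N$. Each arises from a bounded number of pairs $(\eta,\zeta)$, with a bound independent of $N$. Using \eqref{eq:lower},
\[
CZ^\alpha_N\geq\sum_{\eta\in\mathcal H,\ |\eta|\leq N/2}w_\alpha(\eta)\,Z^\alpha_{N-\lfloor|\eta|\rfloor}\geq c_0\sum_{\eta\in\mathcal H,\ |\eta|\leq N/2}w_\alpha(\eta).
\]
The right side tends to infinity with $N$, which is a contradiction.
\end{proof}

\section{From bounded sums to boundary maps}\label{sec:map}

In this section and the next, $\Gamma=\pi_1(S)$ and $\Theta\subset\Delta$ is nonempty.

\begin{prop}\label{prop:map}
If $Z^\alpha_n$ is bounded for every $\alpha\in\Theta$, there is an equivariant map $f\colon S^1\to\F$ of bounded variation.
\end{prop}

\begin{proof}
Cut the circle of radius $n\geq1$ about $o$ into half-open arcs of length between $1$ and $2$. For each arc choose an element of $A_n$ whose orbit point is within $R_0$ of the initial point of the arc. For $x\in S^1$, let $\gamma_n(x)$ be the element chosen for the arc that meets the ray from $o$ to $x$.

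Each element is chosen a bounded number of times, and adjacent arcs give elements at bounded distance. By Lemma~\ref{lem:cartan}, the step function $f_n(x)=\Xi(\gamma_n(x))$ has variation at most $C\sum_{\alpha\in\Theta}Z_n^\alpha$. This is bounded in $n$.

Each arc subtends an angle at most $Ce^{-n}$ at $o$. So for $\alpha\in\Theta$,
\[
\int_{S^1}\sum_nw_\alpha(\gamma_n(x))\,dx\leq C\sum_ne^{-n}Z_n^\alpha<\infty.
\]
The set $\Omega$ on which these series converge thus has full Lebesgue measure. By Lemma~\ref{lem:cartan}, $f_n$ converges on $\Omega$ to a map $f$. Moreover $\Xi(\eta_j)\to f(x)$ for any sequence $\eta_j$ tending to $x\in\Omega$ at bounded distance from the ray to $x$.

For $s\in\Gamma$, the sequence $s\gamma_n(x)$ follows the ray to $sx$ at bounded distance. By Lemma~\ref{lem:cartan} again, $\Omega$ is invariant and $f(sx)=sf(x)$. The map $f$ has bounded variation on the dense set $\Omega$. Its right limits define the required map on $S^1$.
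\end{proof}

\section{Equivariant curves of bounded variation}\label{sec:bv}

Until Section~\ref{sec:converse}, we assume that $\rho$ is Zariski dense and that $f\colon S^1\to\F$ is equivariant and of bounded variation. Replacing $f$ by its right limits, we take it to be right continuous. Let $f_\alpha$ be its image in $\PP(V_\alpha)$.

\subsection{Spans and blow-ups}\label{sec:blow}

\begin{lem}\label{lem:span}
Let $W$ be a finite-dimensional $G$-module and let $I\subset S^1$ be an open arc. Suppose that a subspace $E(J)\subset W$ is attached to each open subarc $J\subset I$. Assume that $E(J)$ increases with $J$, and that $\gamma^2E(J)\subset E(J)$ whenever $\gamma J\subset J$. Then $E(J)$ is $G$-invariant for some $J$.
\end{lem}

\begin{proof}
Choose $J_0$ such that $E=E(J_0)$ has minimal dimension. Then $E(J)=E$ for all $J\subset J_0$. If the attracting fixed point $\gamma^+$ lies in $J_0$, then $\gamma$ maps a small arc around $\gamma^+$ into itself, so $\gamma^2E=E$.

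Such elements have Zariski dense image. Indeed, fix one of them, $\gamma_0$. For any $\eta\in\Gamma$ we have $\eta\gamma_0^+\neq\gamma_0^-$, so $(\gamma_0^k\eta)^+\in J_0$ for $k\geq k_0$. The Zariski closure of $\{\rho(\gamma_0)^k:k\geq k_0\}$ contains the identity. So the Zariski closure of our set contains $\rho(\eta)$.

It follows that $g^2E=E$ for every $g\in G$, and squares generate $G$.
\end{proof}

Applying this to the span of $f_\alpha(J)$ gives the following.
\begin{equation}\label{eq:spans}
\text{For every arc $I$ and every $\alpha\in\Theta$, the set $f_\alpha(I)$ spans $V_\alpha$.}
\end{equation}

For $\gamma\neq e$, call $d(\gamma)=(b_\gamma,l_\gamma,(D_{\gamma,\alpha})_{\alpha\in\Theta})$ the \emph{datum} of $\gamma$. The closure $\Dd$ of the set of data is compact. Each $d=(b,l,(D_\alpha))\in\Dd$ defines maps $\psi_{d,\alpha}$ and $T_{d,\alpha}$ as in Section~\ref{sec:charts}, and Lemma~\ref{lem:wedge} applies to them.

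A nondegenerate closed arc $I$ is \emph{good} for $d$ if $b\notin I$ and, for all $\alpha\in\Theta$, the closure of $f_\alpha(I)$ misses the hyperplane $\PP(l^{-1}V'_\alpha)$. By \eqref{eq:spans} and right continuity, every arc contains a good arc for $d$.

We shall use the following \emph{compactness argument} several times. Suppose that for each $d\in\Dd$ we have chosen a good arc, and finitely many functions of the datum that are continuous near $d$ and positive at $d$. On a compact neighbourhood of $d$ the arc remains good and the functions are bounded below. Finitely many such neighbourhoods cover $\Dd$. Hence there are constants $R,c>0$ and, for each $\gamma\neq e$, an arc $I_\gamma$ taken from a finite list, such that:
\begin{itemize}
\item the functions chosen with $I_\gamma$ are at least $c$ at $d(\gamma)$;
\item $\gamma I_\gamma\subset O_R(\gamma)$;
\item $f_\alpha(I_\gamma)$ is at distance at least $c$ from $\PP(l_\gamma^{-1}V'_\alpha)$ for all $\alpha\in\Theta$.
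\end{itemize}
By the last property, $\psi_{\gamma,\alpha}$ is uniformly bounded on $f_\alpha(I_\gamma)$. So \eqref{eq:action} gives, for $x,x'$ in the closure of $f_\alpha(I_\gamma)$ and tangent vectors $\tau$ at $x$,
\begin{equation}\label{eq:distort}
d(\gamma x,\gamma x')\geq c\,w_\alpha(\gamma)\,|\psi_{\gamma,\alpha}(x)-\psi_{\gamma,\alpha}(x')|,\qquad
|d\gamma(\tau)|\geq c\,w_\alpha(\gamma)\,|d\psi_{\gamma,\alpha}(\tau)|.
\end{equation}

\subsection{Continuity}

\begin{prop}\label{prop:cont}
The map $f$ is continuous.
\end{prop}

\begin{proof}
Suppose that some $f_\alpha$ has a jump. The set of jumps is invariant, hence dense. For an arc $J$, let $E(J)\subset\Lambda^2V_\alpha$ be spanned by the vectors $p\wedge q$, where $[p]=f_\alpha(y^-)$ and $[q]=f_\alpha(y)$ for a jump $y\in J$.

Let $d\in\Dd$. By Lemmas~\ref{lem:span} and~\ref{lem:wedge}, $T_{d,\alpha}$ does not vanish on any $E(J)$. By \eqref{eq:psiT}, a good arc for $d$ therefore contains two distinct interior points at which $\psi_{d,\alpha}\circ f_\alpha$ jumps. The compactness argument and \eqref{eq:distort} show that every shadow $O_R(\gamma)$ contains two jumps of $f_\alpha$ of size at least $c\,w_\alpha(\gamma)$.

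Given $\eta>0$, choose a finite set of jumps outside which the total size of the jumps is at most $\eta$. For large $n$, each shadow of $A_n$ contains at most one point of this set. So $cZ_n^\alpha\leq M_R\eta$. For small $\eta$ this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Tangent directions}

Embed $\PP(V_\alpha)$ in a Euclidean space by $[p]\mapsto p\otimes p/|p|^2$. Write $df_\alpha=\tau_\alpha\,m_\alpha$, where $m_\alpha$ is the length measure on $S^1$ and $\tau_\alpha$ is the unit tangent vector. The measure $m_\alpha$ is finite and has no atoms. It has full support by \eqref{eq:spans}. By equivariance,
\begin{equation}\label{eq:equiv}
m_\alpha(\gamma B)=\int_B|d\gamma(\tau_\alpha)|\,dm_\alpha,\qquad
\tau_\alpha(\gamma y)=\frac{d\gamma(\tau_\alpha(y))}{|d\gamma(\tau_\alpha(y))|}\quad\text{for almost every }y.
\end{equation}
For a Borel set $B$ and an arc $J$, let $E_B(J)\subset\Lambda^2V_\alpha$ be the smallest subspace containing $p\wedge\dot p$ for almost every $y\in J\cap B$. Here $[p]=f_\alpha(y)$, and $\dot p$ represents $\tau_\alpha(y)$.

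\begin{lem}\label{lem:mass}
Let $B\subset S^1$ be invariant with $m_\alpha(B)>0$. Then $T_{d,\alpha}(E_B(J))\supset\g_{-\alpha}v_\alpha$ for every $d\in\Dd$ and every arc $J$. The arcs $I_\gamma$ can be chosen so that
\[
m_\alpha\bigl(\gamma(I_\gamma\cap B)\bigr)\geq c\,w_\alpha(\gamma)\qquad\text{for all }\gamma\neq e.
\]
In particular $w_\alpha(\gamma)\to0$ as $\gamma\to\infty$.
\end{lem}

\begin{proof}
The translates of any open arc cover $S^1$, so $B$ has positive measure in every arc. The first claim follows from Lemmas~\ref{lem:span} and~\ref{lem:wedge}. By \eqref{eq:psiT}, the integral $\int_{I\cap B}|d\psi_{d,\alpha}(\tau_\alpha)|\,dm_\alpha$ is then positive for any good arc $I$. Apply the compactness argument to this integral, and use \eqref{eq:distort} and \eqref{eq:equiv}. The last claim holds because $m_\alpha$ has no atoms and the shadows shrink.
\end{proof}

\begin{prop}\label{prop:tangent}
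For every $\alpha\in\Theta$ one has $\dim\g_\alpha=1$, and $(f(y),\tau_\alpha(y))\in\Cc_\alpha$ for $m_\alpha$-almost every $y$.
\end{prop}

\begin{proof}
We drop the index $\alpha$ from $m$, $\tau$, $w$ and $\psi$. Let $\theta(y)$ be the distance from $(f(y),\tau(y))$ to the compact set $\Cc_\alpha$. Let $B$ be an invariant set of positive measure, and put $B_\eta=B\cap\{\theta\leq\eta\}$. We shall prove that
\begin{equation}\label{eq:claim}
\dim\g_\alpha=1\qquad\text{and}\qquad\inf_{\eta>0}m(B_\eta)>0.
\end{equation}
This suffices. Taking $B=S^1$ gives the first assertion. The set $\{\theta>0\}$ is invariant up to a null set and violates the second part of \eqref{eq:claim}, so it has measure zero.

Fix $R$, $c$ and the arcs $I_\gamma$ given by Lemma~\ref{lem:mass} for $B$. They do not depend on $\eta$. Fix $\eta>0$ and a number $\kappa>m(B_\eta)$.

\emph{Step 1: choice of a scale.} By Lemma~\ref{lem:lusin} there are vectors $e_\gamma$ and positive numbers $\eta_n\to0$ with
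\[
\sum_{\gamma\in A_n}\int_{O_R(\gamma)}|\tau-e_\gamma|\,dm\leq\eta_n.
\]
We also have $\sum_{\gamma\in A_n}m(O_R(\gamma)\cap B_\eta)\leq M_R\kappa$. Compare these two sums with $\sum_{\gamma\in A_n}w(\gamma)\geq c_0$. We find $\gamma_n\in A_n$ such that
\begin{equation}\label{eq:scale}
\int_{O_R(\gamma_n)}|\tau-e_{\gamma_n}|\,dm\leq\frac{2\eta_n}{c_0}\,w(\gamma_n),\qquad
m(O_R(\gamma_n)\cap B_\eta)\leq\frac{2M_R\kappa}{c_0}\,w(\gamma_n).
\end{equation}
Passing to a subsequence, we may assume that $I_{\gamma_n}=I$ is constant, that $d(\gamma_n)\to d$, and that $k_{\gamma_n}\to k$. The arc $I$ is good for $d$.

\emph{Step 2: the blow-up is straight.} By Lemma~\ref{lem:mass}, $w_\beta(\gamma_n)\to0$ for all $\beta\in\Theta$. Formula \eqref{eq:action} then shows that, uniformly for $y\in I$,
\[
\gamma_nf(y)\to kP^+,\qquad Y_n(y):=\frac{d\gamma_n(\tau(y))}{w(\gamma_n)}\to Y(y):=k\cdot d\psi_d(\tau(y)).
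\]
Here $V'_\alpha$ is identified with the tangent space of $\PP(V_\alpha)$ at $[v_\alpha]$. By Lemma~\ref{lem:mass} and \eqref{eq:equiv}, $\int_{I\cap B}|Y|\,dm\geq c$.

Change variables in the first inequality of \eqref{eq:scale}, using \eqref{eq:equiv}. This gives
\[
\int_I\bigl|Y_n-|Y_n|\,e_{\gamma_n}\bigr|\,dm\longrightarrow0.
\]
So the vectors $e_{\gamma_n}$ converge to a vector $e$, and $Y=|Y|\,e$ almost everywhere on $I$. By \eqref{eq:psiT}, the space $T_{d,\alpha}(E_B(I))$ is then contained in a line. By Lemma~\ref{lem:mass} it contains $\g_{-\alpha}v_\alpha$. Hence $\dim\g_\alpha=1$, and $Y(y)\in k\,\g_{-\alpha}v_\alpha$ almost everywhere.

\emph{Step 3: conclusion.} For almost every $y\in I$ with $Y(y)\neq0$, the pair
\[
\bigl(f(\gamma_ny),\tau(\gamma_ny)\bigr)=\bigl(\gamma_nf(y),Y_n(y)/|Y_n(y)|\bigr)
\]
converges to a point of $\Cc_\alpha$. So $\theta(\gamma_ny)\to0$. By \eqref{eq:equiv} and Fatou's lemma,
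\[
\liminf_n\frac{m(\gamma_nI\cap B_\eta)}{w(\gamma_n)}\geq\int_{I\cap B}|Y|\,dm\geq c.
\]
The second inequality of \eqref{eq:scale} now gives $\kappa\geq cc_0/(2M_R)$. As $\kappa>m(B_\eta)$ was arbitrary, \eqref{eq:claim} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $h_\alpha\leq1$ or $\delta_\alpha\leq1$. By Propositions~\ref{prop:dich} and~\ref{prop:surface}, $\Gamma$ has a finite index subgroup isomorphic to some $\pi_1(S)$. The restriction of $\rho$ to it is Zariski dense and satisfies the same hypothesis. Apply Propositions~\ref{prop:dich}, \ref{prop:map} and~\ref{prop:tangent} to this restriction, with $\Theta=\{\alpha\}$.
\end{proof}

\subsection{Positivity}

From now on $G$ has a $\Theta$-positive structure. Pull back the sign cover of $\alpha\in\Theta$ by the continuous map $f$. This gives a $\Gamma$-equivariant double cover of $S^1$. By Proposition~\ref{prop:tangent}, the vector $\tau_\alpha$ defines an equivariant section $\sigma_\alpha$ of it, $m_\alpha$-almost everywhere.

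\begin{lem}\label{lem:sign}
The section $\sigma_\alpha$ agrees almost everywhere with a continuous section.
\end{lem}

\begin{proof}
Over a proper arc $I$ the cover is trivial, and $\sigma_\alpha$ splits $I$ into two sets $I^+$ and $I^-$. Suppose that one of them is null for some open arc. The translates of this arc cover $S^1$, and $m_\alpha$ has full support, so the lemma follows.

Otherwise both signs have positive measure in every arc. If $J\subset I$ and $\gamma J\subset J$, then $\gamma$ preserves or exchanges the two signs on $J$, so $\gamma^2$ preserves them. Hence Lemma~\ref{lem:span} applies to $E_{I^+}(J)$ and to $E_{I^-}(J)$. By Lemma~\ref{lem:wedge}, both integrals $\int_{I^\pm}|d\psi_{d,\alpha}(\tau_\alpha)|\,dm_\alpha$ are positive when $I$ is good for $d$. The compactness argument then shows that each of the two signs has measure at least $c\,w_\alpha(\gamma)$ in $O_R(\gamma)$.

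Cover $S^1$ by two proper open arcs and trivialize the cover over each. Apply Lemma~\ref{lem:lusin} to the two resulting functions with values $\pm1$, extended by zero. For large $n$, each shadow of $A_n$ lies in one of the two arcs. We conclude that $Z^\alpha_n\to0$, contradicting \eqref{eq:lower}.
\end{proof}

\begin{teo}\label{thm:positive}
The map $f$ is positive.
\end{teo}

\begin{proof}
After conjugating $\rho$, there is an open arc $I$ on which $f(y)=u(y)P^+$, where $u\colon I\to\U^-$ is continuous and of bounded variation. Write $u^{-1}du=Y\nu$, where $\nu=\sum_{\alpha\in\Theta}m_\alpha$ and $Y$ takes values in the Lie algebra of $\U^-$.

Let $\alpha\in\Theta$. The image of $Y(y)$ in $\g/\mathfrak p_\alpha$ is a nonnegative multiple of $u(y)^{-1}\tau_\alpha(y)$. By Proposition~\ref{prop:tangent} and Lemmas~\ref{lem:cone} and~\ref{lem:sign}, there is a sign $\eps_\alpha$ such that this image lies in that of $\eps_\alpha c_\alpha$ almost everywhere on $I$. Every root of $\U^-$ involves some $\alpha\in\Theta$, and its root space then injects into $\g/\mathfrak p_\alpha$. Therefore
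\[
Y(y)\in\bigoplus_{\alpha\in\Theta}\eps_\alpha c_\alpha\qquad\text{for $\nu$-almost every }y\in I.
\]
By the Trotter formula, the exponential of this cone lies in the closed semigroup $\U^\eps_{\geq0}$. Parametrize $I$ by $\nu$, and approximate $Y$ in $L^1$ by step functions with values in the cone. We obtain $u(y)^{-1}u(y')\in\U^\eps_{\geq0}$ for $y<y'$ in $I$.

The flags that are not transverse to $f(y)$ lie in finitely many hyperplanes. By \eqref{eq:spans} and continuity, there is $y''\in(y,y')$ such that $f(y'')$ is transverse to $f(y)$. By \eqref{eq:semigroup}, first $u(y)^{-1}u(y'')$ and then $u(y)^{-1}u(y')$ belongs to $\U^\eps_{>0}$.

So for $y_1<\dots<y_k$ in $I$, the tuple $(\omega P^+,f(y_1),\dots,f(y_k))$ is positive, and hence so is $(f(y_1),\dots,f(y_k))$. Every finite subset of $S^1$ is moved into $I$ by some element of $\Gamma$. Thus $f$ is positive.
\end{proof}

\subsection{The entropy of positive representations}\label{sec:converse}

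The following is known \cite{PS,PSW2,Sam,Yao}. We include the short proof that our setting provides. Zariski density is not assumed here.

\begin{prop}\label{prop:converse}
Let $\rho$ be $\Theta$-positive. Then its boundary map $f$ has bounded variation, and $h_\alpha(\rho)=\delta_\alpha(\rho)=1$ for all $\alpha\in\Theta$.
\end{prop}

\begin{proof}
We use Fact~\ref{fact:GLW} and standard properties of Anosov representations \cite{GGKW}: $f$ is continuous and transverse, $\Xi(\gamma)\to f(x)$ when $\gamma o\to x$, and $\alpha(\mu(\gamma))\geq c|\gamma|-C$.

Let $b\in S^1$, and choose $l\in K$ with $lf(b)=\omega P^+$. For $y\neq b$ write $lf(y)=u(y)P^+$ with $u(y)\in\U^-$. Then $u(y)^{-1}u(y')$ lies in a fixed $\U^\eps_{>0}$ for $y<y'$. Let $\pi\colon\U^-\to\bigoplus_{\alpha\in\Theta}\uu_\alpha$ be the projection of the logarithm. It is a homomorphism. So the increments of $\pi\circ u$ lie in $\bigoplus\eps_\alpha\mathring c_\alpha$, and $\pi\circ u$ has bounded variation on compact arcs. In the products of Fact~\ref{fact:GW}, $\sum|Y_j|$ is at most a constant times the norm of their image under $\pi$. Hence $f$ has bounded variation.

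Now let $d=(b,l,(D_\alpha))$ be a limit of data $d(\gamma)$ with $\gamma\to\infty$. Then $lf(b)=\omega P^+$, so every closed arc avoiding $b$ is good. The component of $\psi_{d,\alpha}(f_\alpha(y))$ on $\g_{-\alpha}v_\alpha$ is given by the $\g_{-\alpha}$-component of $\pi(u(y))$. By Lemma~\ref{lem:cone} it is strictly monotone in $y$. The compactness argument, applied to the set of such limits, shows that $f_\alpha(O_R(\gamma))$ has diameter at least $c\,w_\alpha(\gamma)$ for all but finitely many $\gamma$. So $Z_n^\alpha$ is bounded. As $w_\alpha$ decays exponentially, $\delta_\alpha\leq1$.

Every conjugacy class has a representative $\gamma$ whose axis meets $B(o,R_0)$. Along such elements, every limit of $\gamma/\|\gamma\|$ in $\End(V_\alpha)$ has rank one, and has nonzero trace by transversality. So $\chi_\alpha(\lambda(\gamma))\geq\chi_\alpha(\mu(\gamma))-C$. In the basis $(\chi_\beta)$, the root $\alpha$ has nonpositive coefficients for $\beta\neq\alpha$, and $\chi_\beta\circ\lambda\leq\chi_\beta\circ\mu$. Therefore $\alpha(\lambda(\gamma))\geq\alpha(\mu(\gamma))-C$, and $h_\alpha\leq\delta_\alpha$. We conclude by Theorem~\ref{thm:A}(1).
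\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Proposition~\ref{prop:converse} shows that (1) implies the other three conditions. Each of (2) and (3) implies (4), by Propositions~\ref{prop:dich} and~\ref{prop:map}. Theorem~\ref{thm:positive} shows that (4) implies (1).
\end{proof}

\section{Representations that are not Zariski dense}\label{sec:nondense}

We now prove Theorem~\ref{thm:A}(2). One direction is Proposition~\ref{prop:converse}. For the other, let $G$ be simple and either split or complex, and suppose that $h_\alpha(\rho)\leq1$ for all $\alpha\in\Delta$. The comparison of simple roots below is in the spirit of Sambarino's work on Zariski closures \cite{Sam}.

We first treat the case where $\rho$ is reductive. Let $H$ be the identity component of its Zariski closure, and let $\Gamma_0=\rho^{-1}(H)$. After conjugation, $H$ is stable under the Cartan involution $\vartheta$ and has a Cartan subspace $\aaa_H\subset\aaa$. Let $\lambda_H\colon\Gamma_0\to\aaa_H$ be the Jordan projection in $H$. Its component in the centre of $H$ is a homomorphism. The vector $\lambda(\gamma)$ is the dominant Weyl translate of $\lambda_H(\gamma)$, so
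\begin{equation}\label{eq:roots}
|\nu(\lambda_H(\gamma))|\geq\min_{\alpha\in\Delta}\alpha(\lambda(\gamma))\qquad\text{for every root $\nu$ of $G$.}
\end{equation}
Since the entropies are finite, the right side is positive for $\gamma\neq e$. Moreover it is below any given bound on only finitely many conjugacy classes.

\emph{Step 1: the simple factors of $H$.} The group $H$ has a noncompact simple factor, since otherwise $\lambda_H$ would vanish on commutators. Each simple root $\beta$ of $H$ is the restriction of a root of $G$. By \eqref{eq:roots}, its entropy $h_\beta$ for $\Gamma_0$ is at most $1$, hence equal to $1$.

Apply Theorem~\ref{thm:C} to the projection of $\rho|_{\Gamma_0}$ to the adjoint group of a noncompact simple factor. All simple roots have multiplicity one, so the factor is split. By Theorem~\ref{thm:B} and Fact~\ref{fact:GLW}, the projection is a Hitchin representation.

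\emph{Step 2: a single Weyl chamber.} We claim that each root $\nu$ of $G$ has constant sign on $\lambda_H(\Gamma_0\smallsetminus\{e\})$. Suppose that $\nu(\lambda_H(\gamma))>0>\nu(\lambda_H(\eta))$. The elements $\rho(\gamma)$ and $\rho(\eta)$ are loxodromic, hence semisimple. So the Cartan and Jordan projections of their powers differ by bounded amounts. Apply both parts of Lemma~\ref{lem:prod} to the product of the noncompact simple factors of $H$. For all $i,j\geq1$ we find $s,s'$ in a fixed finite set with
\[
\lambda_H(\gamma^is\eta^js')=i\lambda_H(\gamma)+j\lambda_H(\eta)+O(1),\qquad \ell(\gamma^is\eta^js')=i\ell(\gamma)+j\ell(\eta)+O(1).
\]
Let $i,j\to\infty$ in such a way that $\nu$ stays bounded on the first expression. This gives infinitely many conjugacy classes on which \eqref{eq:roots} is bounded, a contradiction.

After conjugating by the Weyl group, we may therefore assume that $\lambda_H=\lambda$ on $\Gamma_0$.

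\emph{Step 3: simple roots restrict to simple roots.} Let $\beta$ be a simple root of $H$, and let $\nu$ be a root of $G$ restricting to $\beta$. Then $\nu$ is positive, of some height $k$, and $\beta\circ\lambda\geq k\min_\alpha\alpha\circ\lambda$. So $1=h_\beta\leq1/k$, and $\nu$ is simple. A root vector of $H$ for $\beta$ thus has the form
\[
E_\beta=\sum_{\alpha\in\Delta_\beta}E_{\beta,\alpha},\qquad 0\neq E_{\beta,\alpha}\in\g_\alpha,
\]
where the $\Delta_\beta$ are disjoint subsets of $\Delta$.

These subsets cover $\Delta$. Indeed, a difference of simple roots is not a root, so $[E_\beta,\vartheta E_\beta]$ is a combination of the coroots of $\Delta_\beta$. These brackets span the semisimple part of $\aaa_H$. If $\alpha$ belonged to no $\Delta_\beta$, then $\chi_\alpha$ would vanish on this part. So $\chi_\alpha\circ\lambda$ would be a homomorphism on $\Gamma_0$, although it is positive on all nontrivial elements.

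If $\alpha\in\Delta_\beta$ and $\alpha'\in\Delta_{\beta'}$ are adjacent in the Dynkin diagram and $\beta\neq\beta'$, then $[E_\beta,E_{\beta'}]$ has a nonzero component in $\g_{\alpha+\alpha'}$. The diagram of $G$ is connected, so $H$ has only one noncompact simple factor.

\emph{Step 4: conclusion.} For any choice of signs, $\sum_\beta\pm E_\beta$ is a regular nilpotent element of $\g$. Its centralizer in $G$ is unipotent. Hence $H$ has trivial centre and no compact factor. So $H$ is split, simple and adjoint, and its principal homomorphisms are principal in $G$.

If $G$ is split, it follows that $\rho|_{\Gamma_0}$ is a Hitchin representation into $G$. If $G$ is complex, conjugate by the maximal torus so that the $E_{\beta,\alpha}$ are Chevalley generators. The opposite root vectors of $H$ are then real as well, since their brackets with the $E_\beta$ lie in $\aaa$. So $H$ lies in the split real form, and $\rho|_{\Gamma_0}$ is Hitchin there.

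The positive boundary map of $\Gamma_0$ sends each $\gamma^+$ to the attracting flag of $\rho(\gamma)$. It is therefore equivariant under all of $\Gamma$. In the complex case, $\rho(\gamma)$ and its complex conjugate agree on a positive triple of real flags. Such a triple has trivial stabilizer, so $\rho(\gamma)$ is real. In both cases $\rho$ is positive, hence Hitchin.

Finally, let $\rho$ be arbitrary, and apply the above to its semisimplification. The Lie algebra of the Zariski closure of the latter contains a regular nilpotent element, so it lies in no proper Levi subalgebra. Hence $\rho$ was reductive to begin with. This proves Theorem~\ref{thm:A}.\qed

\section{Examples}\label{sec:examples}

We write $\lambda_1\geq\lambda_2\geq\dots$ for the logarithms of the moduli of the eigenvalues of a matrix.

\subsection{$G=\PSL_n(\R)$ and $G=\PSL_n(\CC)$}
The simple roots are $\lambda_i-\lambda_{i+1}$. For any representation of $\pi_1(S)$, the number of conjugacy classes with $\lambda_i-\lambda_{i+1}\leq T$ has exponential growth rate at least one. All $n-1$ rates equal one exactly for the Hitchin representations and their conjugates. For $\PSL_2(\CC)$ this recovers Bowen's theorem. By Theorem~\ref{thm:C}, if the image is Zariski dense in $\PSL_n(\CC)$, viewed as a real group, then every one of these rates exceeds one.

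\subsection{$G$ is Hermitian of tube type}
Here $\Theta$ has one element, and for $\Sp_{2n}(\R)$ it is $2\lambda_n$. A Zariski dense representation has extremal Toledo number if and only if this one entropy is minimal. So the equality cases of the Milnor--Wood inequality and of Theorem~\ref{thm:A}(1) coincide on Zariski dense representations.

\subsection{$G=\SO_0(p,q)$ with $2\leq p<q$}
A Zariski dense representation is $\Theta$-positive if and only if the entropies of $\lambda_i-\lambda_{i+1}$ equal one for $1\leq i<p$. The remaining simple root $\lambda_p$ has multiplicity $q-p$. By Theorem~\ref{thm:C}, its entropy exceeds one for every Zariski dense representation when $q\geq p+2$.

\subsection{The role of Zariski density}
Let $j\colon\pi_1(S)\to\SL_2(\R)$ be Fuchsian, and let $j'$ be its conjugate by a matrix of determinant $-1$. The sum $j\oplus j'$ into $\Sp_4(\R)$ has Toledo number zero, so it is not positive. But $2\lambda_2$ is the hyperbolic length, whose entropy is one. Thus (2) does not imply (1) in Theorem~\ref{thm:B} without Zariski density.

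The sum of $j$ and the trivial line, in $\SL_3(\R)$, has a smooth limit curve in the full flag variety and is not Hitchin. So (4) does not imply (1) without Zariski density, even for split groups. Both entropies of this representation equal two, in agreement with Theorem~\ref{thm:A}.

\end{document}
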